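\documentclass[reqno,10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\ph}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Hartree Dynamics for Collapsing Boson Stars]{Validity and Breakdown of Hartree Dynamics\\ for Collapsing Boson Stars}
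\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ semi-relativistic Bosons with gravitation constant $G=\lambda/N$, and ask how far the star can collapse before the Hartree approximation fails. Let $r(t)$ be the radius of the Hartree solution. For every collapsing solution, the fraction of particles outside the condensate is eventually at least of order $\min\{1,N^{-1}r(t)^{-2}\}$. We prove the matching upper bound for collapsing solutions at the Chandrasekhar coupling, and uniformly for a family of contracting solutions at slightly larger couplings. For these solutions, Hartree theory is valid exactly as long as the star is much larger than the Planck length $\sqrt G$. At the critical coupling we also find what replaces it at the Planck length: the one-particle marginal becomes a Gaussian mixture of translates of the Hartree state.
\end{abstract}

\maketitle

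\section{Introduction}

A Boson star of $N$ particles in $\bR^3$ is modeled, in units with $\hbar=c=m=1$, by the Hamiltonian
\begin{equation}\label{HN}
H_N=\sum_{j=1}^N h_j-\frac{\lambda}{N}\sum_{i<j}^N\frac{1}{|x_i-x_j|+\alpha_N},\qquad h=(1-\Delta)^{1/2},
\end{equation}
on the symmetric subspace of $L^2(\bR^{3N})$. The gravitation constant is $G=\lambda/N$. The small cutoff $\alpha_N>0$ makes $H_N$ self-adjoint for every $\lambda$. For large $N$, the evolution $\psi_{N,t}=e^{-itH_N}\psi_{N,0}$ of a condensate is compared with a normalized solution of the Hartree equation
\begin{equation}\label{Hartree}
i\partial_t\ph_t=h\ph_t-V[\ph_t]\ph_t,\qquad V[u]=\lambda|\cdot|^{-1}*|u|^2 ,
\end{equation}
which conserves the energy $\mathcal E(u)=\la u,hu\ra-\frac12\la u,V[u]u\ra$. Let $\gamma_{N,t}$ be the one-particle marginal of $\psi_{N,t}$, with trace one. We measure the error by the depletion
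\begin{equation}
d_N(t)=1-\la\ph_t,\gamma_{N,t}\ph_t\ra,\qquad\text{for which}\qquad
2d_N(t)\le\Tr\big|\gamma_{N,t}-|\ph_t\ra\la\ph_t|\big|\le2\sqrt{d_N(t)} .
\end{equation}

Lieb and Yau \cite{LY} showed that the threshold of stability is asymptotically the Chandrasekhar coupling $\lambda_c$, given by
\begin{equation}\label{lambdac}
\frac1{\lambda_c}=\sup_{\|u\|=1}\ \frac{1}{2\la u,|\nabla|u\ra}\iint\frac{|u(x)|^2|u(x')|^2}{|x-x'|}\,dx\,dx' .
\end{equation}
Equation \eqref{Hartree} is locally well-posed in $H^k$, $k\ge1/2$, with persistence of regularity, and globally so if $\lambda<\lambda_c$ (Lenzmann \cite{L}). For $\lambda>\lambda_c$, Fr\"ohlich and Lenzmann \cite{FL} found solutions that collapse, in the sense that the radius
\begin{equation}
r(t)=\la\ph_t,h\ph_t\ra^{-1}
\end{equation}
tends to zero in finite time.

The mean-field limit was proved for small $\lambda$ by Elgart and Schlein \cite{ES}, and with a rate by Knowles and Pickl \cite{KP}. Michelangeli and Schlein \cite{MS} treated all $\lambda$ at any fixed time before the collapse, building on \cite{RS}, and Lee \cite{Lee} obtained the optimal rate $N^{-1}$ in trace norm. It is also shown in \cite{MS} that the many-body kinetic energy diverges at the collapse time if $N\to\infty$ sufficiently fast. As pointed out there, this condition on $N$ expresses how close to the collapse Hartree theory can be trusted. An analogous result for two-dimensional gases is in \cite{BDN}. Bounds uniform in time are known for dispersing solutions \cite{BDFGL}, and the collapse of many-body ground states is studied in \cite{Ng}.

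The available estimates say little near the collapse. They rest on Gronwall's lemma, with a constant no better than $\exp(C\int_0^t\|\ph_{t'}\|_{H^1}dt')$. For the critical collapse considered below, they lose control when $r(t)$ is of order $(\log N)^{-2}$. To our knowledge, it was not known whether Hartree theory survives down to any negative power of $N$, or where it fails.

In this paper we determine the scale. It is $N^{-1/2}$, which up to the factor $\sqrt\lambda$ is the Planck length $\sqrt G$. Our first theorem says that no collapse is described by Hartree theory beyond this scale.

\begin{thm}\label{thm1}
Let $\lambda>0$, $\ph_0\in H^1(\bR^3)$ with $\|\ph_0\|=1$, and $\psi_{N,0}=\ph_0^{\otimes N}$. There are positive constants $c,C,r_0,N_0$, depending only on $\lambda$ and $\|\ph_0\|_{H^1}$, such that, for every cutoff,
\begin{equation}\label{lower}
d_N(t)\ge c\min\Big\{1,\frac1{Nr(t)^2}\Big\}\qquad\text{whenever } N\ge N_0\text{ and }r(t)\le r_0 .
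\end{equation}
Moreover, $\Tr\mathbf 1_{\mathcal B}\gamma_{N,t}\le C\sqrt N R$ for every ball $\mathcal B$ of radius $R$ and every $t\in\bR$.
\end{thm}

The main result is that the bound \eqref{lower} is attained.

\begin{thm}\label{thm2}
Fix $E>0$ and $K\ge1$. There are $\beta_0,C>0$ such that, for every $\lambda=\lambda_c+\beta$ with $0\le\beta\le\beta_0$, equation \eqref{Hartree} has a smooth, radial, normalized solution $\ph_t$ on a bounded interval $[0,T)$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\|\ph_0\|_{H^1}\le C$, $C^{-1}\le-\dot r/\sqrt{r+\beta}\le C$, and $\lim_{t\to T}r(t)\le C\beta^K$. If $\beta=0$, the solution has energy $E$ and collapses at time $T$, with $r(t)\asymp(T-t)^2$.
\item[(ii)] For all $N\ge2$, $0<\alpha_N\le N^{-4}$, and every normalized symmetric $\psi_{N,0}$,
\begin{equation}\label{upper}
d_N(t)\le\frac{C}{r(t)^2}\Big(d_N(0)+\frac1N\Big),\qquad 0\le t<T .
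\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
For $\psi_{N,0}=\ph_0^{\otimes N}$, large $N$ and small $r(t)$, the two theorems give
\begin{equation}
d_N(t)\asymp\min\{1,N^{-1}r(t)^{-2}\}.
\end{equation}
Hence $\Tr|\gamma_{N,t_N}-|\ph_{t_N}\ra\la\ph_{t_N}||\to0$ if and only if $\sqrt N\,r(t_N)\to\infty$. For $\lambda=\lambda_c$ this reads $T-t_N\gg N^{-1/4}$. The constants are uniform in $\beta$ and $K$ is arbitrary, so the Planck length is reached throughout the window $0\le\lambda-\lambda_c\le N^{-\epsilon}$, for any $\epsilon>0$. This includes the regime $r\ll\beta$, where the radius decreases linearly in time.
\end{rem}

The third theorem shows how the approximation fails. The star keeps its Hartree profile, but its position becomes uncertain.

\begin{thm}\label{thm3}
Let $\lambda=\lambda_c$, let $\ph_t$ and $\alpha_N$ be as in Theorem \ref{thm2}, and let $\psi_{N,0}=\ph_0^{\otimes N}$. There is a centered isotropic Gaussian measure $\mathbb G$ on $\bR^3$, with positive variance, such that, whenever $\sqrt N\,r(t_N)\to r_\infty\in(0,\infty)$,
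\begin{equation}
\Tr\Big|\gamma_{N,t_N}-\int\big|\ph_{t_N}(\cdot-a/\sqrt N)\big\ra\big\la\ph_{t_N}(\cdot-a/\sqrt N)\big|\,d\mathbb G(a)\Big|\longrightarrow0 .
\end{equation}
\end{thm}

\begin{rem}
The upper bound is proved for the solutions constructed here. We do not claim it for arbitrary blowup solutions, and at fixed $\lambda>\lambda_c$ we follow the contraction only down to the radius $(\lambda-\lambda_c)^K$. Theorems \ref{thm2} and \ref{thm3} use the nondegeneracy of the ground state, proved by Chen, Guo, Wei, and Yu \cite{CGWY} and stated in \eqref{nondeg}.
\end{rem}

There are two difficulties in proving \eqref{upper}. The critical star goes through about $N^{1/4}$ internal periods before it reaches the Planck length, so we cannot afford to lose a constant factor per period. Also, at the end a macroscopic number of particles lie outside $\ph_t$, so the fluctuations around $\ph_t$ are not a small perturbation.

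We therefore count the particles outside a condensate that depends on the configuration. The other particles are used to estimate the position and the size of the star, and each particle is compared with the corresponding space-time translate of $\ph$. The count is then corrected to an adiabatic invariant of the linearized flow. All the observables involved are bounded, so the instability of $H_N$ plays no role.

This combines the counting method of Pickl \cite{P} with the modulation theory of Weinstein \cite{W}. Measuring some particles to learn the state of the others is familiar from de Finetti theorems \cite{BH}. Brooks and Seiringer \cite{BS} localized the center of mass in a static problem, and its spreading is a known source of fragmentation in attractive gases (see, e.g., \cite{CWB}). The Hartree solutions are only a tool here. Their construction follows the general scheme for minimal mass blowup in \cite{RaS,KLR}; we give it in full because we need all orders and uniformity in $\lambda$.

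Section \ref{sec:lower} contains the proof of Theorem \ref{thm1}. In Section \ref{sec:mod} we state what is needed about the Hartree flow, and in Section \ref{sec:sym} we introduce the observables. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec:main}, and the supporting results in Sections \ref{sec:symproof}--\ref{sec:lin}.

\begin{rem}
Constants $c,C$ do not depend on $N$, $t$ or $\beta$, and $\asymp$ means comparable up to such constants. The norm $\|\cdot\|$ is the $L^2$ norm or the operator norm, and $(f,g)=\re\la f,g\ra$. We write $\tau_af=f(\cdot-a)$, $U_\ell f=\ell^{-3/2}f(\cdot/\ell)$, $\Lambda=x\cdot\nabla+3/2$, and $q_\phi=1-|\phi\ra\la\phi|$. For a one-particle operator $O$ we set $\overline O=N^{-1}\sum_jO_j$. Inequalities between $N$-particle operators are meant on the symmetric subspace.
\end{rem}

\section{Lower Bound on the Depletion}\label{sec:lower}

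\begin{lem}\label{lem:var}
Let $\psi$ be symmetric, $\|\psi\|=\|\phi\|=1$, and $d=\|(q_\phi)_1\psi\|^2$. If $\la\phi,O\phi\ra=0$, then $\|\overline O\psi\|\le2\|O\|(d+N^{-1})^{1/2}$.
\end{lem}

\begin{proof}
Put $q=q_\phi$ and $A=qO(1-q)$, so that $O=Oq+A$. Then $\|\overline{Oq}\,\psi\|\le\|O\|\sqrt d$. Since $\la A_1\psi,A_2\psi\ra=\la A_1q_2\psi,A_2q_1\psi\ra$, we also have $\|\overline A\psi\|^2\le\|O\|^2(N^{-1}+d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $\varrho\ge0$ is integrable, $\mathcal B$ is a ball of radius $R$, and $|a|=2R$, then telescoping over the disjoint balls $\mathcal B+ja$ gives
\begin{equation}\label{tele}
\int_{\mathcal B}\varrho\le\|\varrho-\tau_a\varrho\|_{L^1}.
\end{equation}
Let $\psi=\psi_{N,t}$ and $\psi'=\tau_a^{\otimes N}\psi$. As $H_N$ commutes with translations,
\begin{equation}\label{overlap}
|\la\psi,\psi'\ra|^2=|\la\ph_0,\tau_a\ph_0\ra|^{2N}\ge1-N|a|^2\|\ph_0\|_{H^1}^2 .
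\end{equation}
So the marginals of $\psi$ and $\psi'$ differ by at most $C\sqrt N|a|$ in trace norm. With \eqref{tele}, this proves the last assertion.

Suppose that $|a|\le a_N:=(2\sqrt N\|\ph_0\|_{H^1})^{-1}$, so that $|\la\psi,\psi'\ra|\ge1/2$. Let $O=|\ph_t\ra\la\ph_t|-|\tau_a\ph_t\ra\la\tau_a\ph_t|$ and $\epsilon=\|O\|$. The expectations of $O$ in $\ph_t$ and $\tau_a\ph_t$ are $\epsilon^2$ and $-\epsilon^2$. By Lemma \ref{lem:var},
\[
2\epsilon^2|\la\psi',\psi\ra|\le\|(\overline O-\epsilon^2)\psi\|+\|(\overline O+\epsilon^2)\psi'\|\le8\epsilon\,(d_N(t)+N^{-1})^{1/2}.
\]
Thus $\varrho=|\ph_t|^2$ satisfies $\|\varrho-\tau_a\varrho\|_{L^1}\le\Tr|O|=2\epsilon\le16(d_N(t)+N^{-1})^{1/2}$. We divide a translation of length $2R$ into steps of length at most $a_N$. By \eqref{tele}, the largest mass $m_R$ of $\varrho$ in a ball of radius $R$ obeys
\begin{equation}\label{mR}
m_R\le16\,(1+2R/a_N)\,(d_N(t)+N^{-1})^{1/2}.
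\end{equation}
For small $r=r(t)$, conservation of energy, the Schwarz inequality, and the Hardy--Littlewood--Sobolev inequality give
\[
\frac1{\lambda r}\le\iint\frac{\varrho(x)\varrho(x')}{|x-x'|}\le\frac1R+m_R^{1/2}\Big(\iint\frac{\varrho(x)\varrho(x')}{|x-x'|^2}\Big)^{1/2}\le\frac1R+\frac{Cm_R^{1/2}}{r}.
\]
For $R=2\lambda r$ we get $m_R\ge c$. Now \eqref{mR} yields $d_N(t)+N^{-1}\ge c\min\{1,N^{-1}r^{-2}\}$. The term $N^{-1}$ can be absorbed if $N$ is large and $r$ is small.
\end{proof}

\section{Modulation of the Collapsing Solution}\label{sec:mod}

Let $Q$ be the positive radial optimizer of \eqref{lambdac} with $\|Q\|=\la Q,|\nabla|Q\ra=1$. It solves $(|\nabla|+1)Q=\lambda_c(|\cdot|^{-1}*Q^2)Q$. Put $Z_0=\Lambda Q$ and $Z_j=\partial_jQ$ for $j=1,2,3$.

Let $\cX$ be the Fr\'echet space of those $f$ for which $(\ell,a)\mapsto\tau_aU_\ell f$ is smooth into $L^2$. Equivalently, $\Lambda^jf\in H^k$ for all $j,k$. Let $\cX_2$ be the space of kernels $k$ for which $(\ell,a)\mapsto(\tau_aU_\ell)^{\otimes2}k$ is smooth into $H^{4/3}(\bR^6)$.

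The small parameter is $\mu=(\ell+\beta)^{1/2}$, where $\ell>0$ is a length. A function of $(\ell,\beta)$, defined for small $\mu$ and with values in $\mathbb C$ or $\cX$, belongs to $S^k$ if every seminorm of each of its derivatives $(\ell\partial_\ell)^j$, $j\ge0$, is $O(\mu^k)$. We set $S^\infty=\bigcap_kS^k$ and
\[
D=\Lambda-\ell\partial_\ell,\qquad\text{so that}\qquad\ell\partial_\ell(U_\ell v)=-U_\ell Dv .
\]
The symbol $O(\ell^\infty)$ means $O(\ell^n)$ for every $n$, uniformly in $\beta$. The next two propositions are proved in Sections \ref{sec:prof} and \ref{sec:lin}.

\begin{prop}\label{prop:sol}
There are $\ell_0,\beta_0,m_0>0$, a radial $v\in Q+S^1$ with $\|v\|=1$, and a real function
\begin{equation}\label{b0}
b\in b_0+S^2,\qquad b_0=m_0^{-1/2}(E\ell+\beta/\lambda_c)^{1/2}\asymp\mu,
\end{equation}
with the following property. Let $0\le\beta\le\beta_0$, and define $\ell(t),s(t)$ by $\dot\ell=-b$, $\dot s=1/\ell$, $\ell(0)=\ell_0$, $s(0)=0$. On the time interval where $\beta^K/2<\ell<2\ell_0$, equation \eqref{Hartree} has a radial normalized solution
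\begin{equation}\label{phiform}
\ph_t=e^{is}U_\ell v(\ell)+O(\ell^\infty).
\end{equation}
The remainder bound holds in every $H^k$ and for all time derivatives. If $\beta=0$, then $\mathcal E(\ph_t)=E$.
\end{prop}

We may decrease $\ell_0$ and $\beta_0$ freely, so that $\mu$ is as small as we wish. Let $T$ be the time at which $\ell=\beta^K$. By \eqref{phiform}, $r=\ell(1+O(\mu))$ and $\dot r=-b(1+O(\mu))$, and part (i) of Theorem \ref{thm2} follows. We write $\partial_s=\ell\partial_t$. Since $b\ge c\sqrt\ell$,
\begin{equation}\label{integrable}
\int_{s(t)}^{s(T)}\ell^{5/8}\,ds\le C\int_0^{\ell(t)}\ell^{-7/8}\,d\ell\le C\ell(t)^{1/8}.
\end{equation}

In rescaled variables, the tangent vectors to the family of space-time translates of $\ph$ are
\[
z_0=q_vDv,\qquad z_j=\partial_jv\quad(j=1,2,3),\qquad z_j\in Z_j+S^1 .
\]
A \emph{projected solution} is a function $\ve_t=q_{\ph_t}\xi_t$, where $\xi_t$ solves the linearization of \eqref{Hartree} around $\ph_t$ and $(\ph_t,\xi_t)=0$. The next proposition says that projected solutions hardly grow in the directions transversal to the $z_j$.

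\begin{prop}\label{prop:F}
There is a real quadratic form $F(\ell;\cdot)$ on $L^2(\bR^3)$ with the following properties.
\begin{enumerate}
\item[(a)] $F(\ell;\ve)=\|\ve\|^2+\la\ve,\sT\ve\ra+\re\la k,\ve\otimes\ve\ra$, where $k$ and the kernel of $\sT$ are bounded in $\cX_2$, together with all their derivatives $(\ell\partial_\ell)^j$.
\item[(b)] $F(\ell;\ve)\asymp\operatorname{dist}(\ve,\operatorname{span}_\bR\{z_0,\dots,z_3\})^2$.
\item[(c)] Let $F_t(\ve)=F(\ell;e^{-is}U_\ell^{-1}\ve)$. For projected solutions, $\partial_sF_t(\ve_t)=F_t'(\ve_t)$, where $F_t'$ is a quadratic form on $\ph_t^\perp$ of Hilbert--Schmidt norm at most $Cb$, and
\[
F_t'(\ve)\le\tfrac18\,b\,F_t(\ve)+Cb^2\|\ve\|^2 .
\]
\end{enumerate}
\end{prop}

We now label the translates $\ph_t^{\sigma,a}=\tau_a\ph_{t+\sigma}$ by position observables. Let $f=(f_0,\dots,f_3)$ with $f_j=\chi_0QZ_j$, where $\chi_0\ge0$ is a radial function in $C_c^\infty$ for which no $f_j$ vanishes identically. By parity, the matrix $\int f_jQZ_k$ is diagonal with positive diagonal entries. Set
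\[
f_t=f(\cdot/\ell)-\la\ph_t,f(\cdot/\ell)\ph_t\ra,\qquad g=(b\sigma/\ell,\,a/\ell),\qquad y=\la\ph_t^{\sigma,a},f_t\ph_t^{\sigma,a}\ra\in\bR^4 ,
\]
with $\ell$ and $b$ evaluated at time $t\in[0,T)$.

For small $g$, the ratio $\ell(t+\sigma)/\ell(t)$ is smooth in $(g,\log\ell)$ with bounded derivatives. By \eqref{phiform}, so is $U_\ell^{-1}\ph_t^{\sigma,a}$, once the phase $e^{is(t+\sigma)}$ is removed. The differential of $g\mapsto y$ at $0$ is diagonal, with entries $\pm2\int f_jQZ_j+O(\mu)$. Hence, for a small fixed $\rho>0$, this map has an inverse on $\{|y|<\rho\}$ with uniformly bounded derivatives. We call the resulting $(\sigma,a)$ the \emph{coordinates} of $y$. We take $\rho$ so small that $b/\ell$ changes by at most a factor $2$ between $t$ and $t+\sigma$.

Fix a smooth compactly supported map $\pi:\bR^4\to\{|y|<\rho\}$ with $\pi(y)=y$ for $|y|\le\rho/2$. For $y\in\bR^4$, let $(\sigma,a)$ be the coordinates of $\pi(y)$, and put
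\[
\phi_y=\ph_t^{\sigma,a},\qquad q(y)=q_{\phi_y},\qquad F_y(\ve)=F_{t+\sigma}(\tau_{-a}\ve).
\]
Then $\phi_0=\ph_t$ and $\la\phi_y,f_t\phi_y\ra=\pi(y)$. Up to $O(\ell^\infty)$, each $q(y)\partial_{y_j}\phi_y$ is a bounded real combination of the null vectors of $F_y$. On the null space, $\ve\mapsto(f_t\phi_y,\ve)\in\bR^4$ is uniformly invertible if $\rho$ and $\mu$ are small. Thus Proposition \ref{prop:F}(b) gives
\begin{equation}\label{coer}
F_y(q(y)\partial_{y_j}\phi_y,\ve)=O(\ell^\infty)\|\ve\|,\qquad F_y(\ve)+C|(f_t\phi_y,\ve)|^2\ge2c_1\|\ve\|^2
\end{equation}
for some $c_1\in(0,1)$. Here and below a quadratic form and its polarization are denoted by the same letter.

\section{Symbol Representation}\label{sec:sym}

A \emph{symbol} of degree $n\ge0$ is a family $B(y)$ of bounded self-adjoint operators on $L^2(\bR^{3n})$, defined for $|y|\le2\sup|f|$. It may depend on $t$ and $\beta$, and we require it to be uniformly bounded together with each of its $y$-derivatives. For a unit vector $u$ we write $B(y;u)=\la u^{\otimes n},B(y)u^{\otimes n}\ra$.

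For an $n$-tuple $J$ of distinct indices in $\{1,\dots,N\}$, let
\[
Y_J=\frac1{N-n}\sum_{j\notin J}f_t(x_j),\qquad Y=\overline{f_t}.
\]
The operator $B(Y_J)_J$ acts as $B(Y_J)$ on the particles in $J$, for fixed positions of the other particles. We define $\Op(B)$ as the average of $B(Y_J)_J$ over all $J$. The modulated fraction of excited particles is
\begin{equation}
\cN=\Op(q)=\frac1N\sum_jq(Y_j)_j,\qquad0\le\cN\le1 .
\end{equation}

Omitting a bounded number of further particles changes $Y_J$ by $O(N^{-1})$. Hence, in operator norm,
\begin{equation}\label{product}
\Op(B\otimes1)=\Op(B)+O(N^{-1}),\qquad\Op(A)\Op(B)=\Op(A\otimes B)+O(N^{-1}).
\end{equation}
We add symbols of different degrees after tensoring with $1$. If $\theta$ is a function with Lipschitz constant $\kappa$, then $\theta(Y)-\theta(Y_J)=O(\kappa/N)$, and $\theta(Y_J)$ commutes with $B(Y_J)_J$. Therefore
\begin{equation}\label{comm}
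\|[\theta(Y),\Op(B)]\|\le C\kappa/N,\qquad\|[\theta(Y),[\theta(Y),\Op(B)]]\|\le C\kappa^2/N^2 .
\end{equation}

We say that $B$ \emph{has Hessian} $\mathcal Q_y$ if $\mathcal Q_y$ is a quadratic form and
\[
B\big(y;(1-\|\ve\|^2)^{1/2}\phi_y+\ve\big)=\mathcal Q_y(\ve)+O(\|\ve\|^3),\qquad\ve\perp\phi_y .
\]
This includes the requirement that the constant and linear terms vanish. In that case $\mathcal Q_y(\ve)=\la\ve,\sT\ve\ra+\re\la k,\ve\otimes\ve\ra$ with a bounded $\sT$ and a symmetric $k\in\phi_y^\perp\otimes\phi_y^\perp$, which we call the pair kernel.

The following three lemmas are proved in Section \ref{sec:symproof}. In all of them $N$ is large.

\begin{lem}\label{lem:pos}
Suppose that for every $y$ the symbol $B$ has a nonnegative Hessian, with pair kernel of norm at most $m$. Then, for $0<\nu\le1$,
\[
\Op(B)\ge-\nu\cN-\frac C\nu\Big(\cN^2+N^{-4/3}+\frac{m^2}N\Big)-\frac CN .
\]
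The same holds with $\phi_y$ replaced by the constant family $\ph_t$, and $\cN$ by $\overline{q_{\ph_t}}$.
\end{lem}

For example, let $O$ be a bounded self-adjoint one-particle operator and $o(y)=\la\phi_y,O\phi_y\ra$. The lemma with $B=4\|O\|^2q-(O-o)^{\otimes2}$ and $\nu=1$, together with \eqref{product}, gives
\begin{equation}\label{onebody}
(\overline O-o(Y))^2\le C\|O\|^2(\cN+N^{-1}).
\end{equation}

\begin{lem}\label{lem:square}
If $\Op(B)\ge c\,\cN-C/N$ for all large $N$, then $\cN^2\le C'(\Op(B)^2+N^{-4/3})$.
\end{lem}

Let $\cD=\partial_s+i\ell[H_N,\cdot\,]$ be the Heisenberg derivative. We write $\la A\ra=\la\psi_{N,t},A\psi_{N,t}\ra$, so that $\partial_s\la A\ra=\la\cD A\ra$.

We call a symbol $B$ \emph{regular} if $\partial_sB$ is a symbol and $B$ is a finite sum of scalar symbols and of integral operators acting on some of the $n$ particles. The kernels, after conjugation by $U_\ell$, are required to be uniformly bounded in $H^{4/3}$, together with each of their $y$-derivatives. Put $\dot f=\partial_sf_t+i\ell[h,f_t]$.

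\begin{lem}\label{lem:der}
The operator $\dot f$ is uniformly bounded. Let $B$ be regular, $\alpha_N\le N^{-4}$, and $\ell\ge N^{-1}$. Then $\cD\Op(B)=\Op(\dot B)+O(N^{-1})$ for a symbol $\dot B$ such that, along every smooth normalized solution $u_t$ of \eqref{Hartree},
\begin{equation}\label{chain}
\dot B(y;u_t)=\partial_s\big[B(y;u_t)\big]+\nabla_yB(y;u_t)\cdot\la u_t,\dot fu_t\ra .
\end{equation}
If $\theta$ is a smooth scalar function with $|\nabla_y^j\theta|\le C_j\kappa^j$ and $1\le\kappa\le N$, then
\begin{equation}\label{chain2}
\cD\theta(Y)=(\partial_s\theta)(Y)+\nabla\theta(Y)\cdot\overline{\dot f}+O(\kappa^2/N).
\end{equation}
\end{lem}

\section{Proof of Main Results}\label{sec:main}

We first turn the form $F$ into an operator. Fix a smooth $\zeta:\bR^4\to[0,1]$ with $\zeta=0$ for $|y|\le\rho/4$ and $\zeta=1$ for $|y|\ge\rho/3$.

\begin{prop}\label{prop:op}
There is a regular symbol $B$ such that $\cF=\Op(B)+C/N$ satisfies
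\begin{equation}\label{Fbounds}
c_1\cN\le\cF\le C(\cN+|Y|^2+N^{-1})
\end{equation}
and, as long as $\ell\ge N^{-2/3}$,
\begin{equation}\label{DF}
\cD\cF\le\tfrac34\,b\,\cF+\frac Cb\,\cF^2+C\zeta(Y)^2+\frac CN .
\end{equation}
\end{prop}

\begin{proof}
Let $\sT_y,k_y$ represent $F_y$ as in Proposition \ref{prop:F}(a). With $q=q(y)$ and $\re A=(A+A^*)/2$, set
\[
B_0=q(1+\sT_y)q+\re\big|(q\otimes q)k_y\big\ra\big\la\phi_y\otimes\phi_y\big|,\qquad B=B_0+C_2\big(q\otimes q+|y-\pi(y)|^2\big).
\]
The rapidly varying phases $e^{is}$ cancel in $B_0$. So $B$ is regular by \eqref{phiform} and Proposition \ref{prop:F}(a). The symbol $B_0$ has Hessian $F_y$.

The symbol $W=\sum_j(f_{t,j}-\pi_j(y))^{\otimes2}$ has Hessian $4|(f_t\phi_y,\ve)|^2$, and $\Op(W)=|Y-\pi(Y)|^2+O(N^{-1})$ by \eqref{product}. By \eqref{coer}, Lemma \ref{lem:pos} applies to $B_0+CW-2c_1q$ with $\nu=c_1$. It gives
\[
\Op(B_0)\ge c_1\cN-C\big(\cN^2+|Y-\pi(Y)|^2+N^{-1}\big).
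\]
Since $\cN^2=\Op(q\otimes q)+O(N^{-1})$, the lower bound in \eqref{Fbounds} follows for large $C_2$. The upper bound follows from the same lemma applied to $Cq-B_0$.

Next we find the Hessian of $\dot B$ for $|y|<\rho/2$. Let $(\sigma,a)$ be the coordinates of $y$, and let $y(t')=\la\ph^{\sigma,a}_{t'},f_{t'}\ph^{\sigma,a}_{t'}\ra$. This curve has constant coordinates, and $\partial_sy=\la\phi_y,\dot f\phi_y\ra$. So \eqref{chain} becomes
\begin{equation}\label{split}
\dot B(y;u_t)=\ell\,\frac d{dt'}\Big|_{t'=t}B_{t'}(y(t');u_{t'})+\nabla_yB(y;u_t)\cdot\big(\la u_t,\dot fu_t\ra-\la\phi_y,\dot f\phi_y\ra\big).
\end{equation}
Take $u_t=(1-\|\ve\|^2)^{1/2}\phi_y+\ve$ with $\ve\perp\phi_y$ smooth, and expand in the size of $\ve$.

To leading order, $B_{t'}(y(t');u_{t'})$ is the translate of $F_{t'+\sigma}$, evaluated on a projected solution. The first term in \eqref{split} therefore has Hessian $(\ell(t)/\ell(t+\sigma))F'_{t+\sigma}(\tau_{-a}\ve)$. In the second term, the bracket is $O(\|\ve\|)$, and
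\[
\partial_{y_j}B(y;u_t)=-2F_y(q\,\partial_{y_j}\phi_y,\ve)+O(\|\ve\|^2).
\]
By \eqref{coer}, this term contributes a Hessian of bounded rank and norm $O(\ell^\infty)$.

By Proposition \ref{prop:F}(c), the symbol $(1-\zeta^2)(\frac14bB+Cb^2q-\dot B)$ thus has a nonnegative Hessian for all $y$, with pair kernel $O(b)$. We apply Lemma \ref{lem:pos} with $\nu=c_1b/4$, and use $\pm\Op(\zeta^2A)\le C\zeta(Y)^2+C/N$ for any symbol $A$. This gives
\[
\Op(\dot B)\le\tfrac14b\,\cF+\big(\tfrac14c_1b+Cb^2\big)\cN+\frac Cb\big(\cN^2+N^{-4/3}\big)+C\zeta(Y)^2+\frac CN .
\]
Now \eqref{DF} follows from \eqref{Fbounds}, Lemmas \ref{lem:square} and \ref{lem:der}, and $b\ge cN^{-1/3}$.
\end{proof}

Inequality \eqref{DF} is useful only where $\cF\ll b^2$ and $Y$ is small, so we insert two cutoffs. Fix a final time $t_*<T$, and let $\ell_*,b_*$ be the values of $\ell,b$ at $t_*$. Let $L\ge1$ and $\vartheta\in C_c^\infty(\bR^4;[0,1])$. For $0\le t\le t_*$ define
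\begin{equation}
\theta(y)=\vartheta(b_*\sigma/\ell_*,\,a/\ell_*),\qquad\kappa=\ell/\ell_*,\qquad\delta=L^2\ell_*^2\,\ell^{-3/4},
\end{equation}
where $(\sigma,a)$ are the coordinates of $y$, and $\theta=0$ for $|y|\ge\rho$.

Note that $c\le b_*\ell/(b\ell_*)\le C\kappa$. We require the support of $\vartheta$ to lie in a small fixed ball, so that $\theta$ is supported in $|y|\le\rho/4$. Then $|\nabla^j\theta|\le C_j\kappa^j$. Also $|\nabla\theta|^2\le C\kappa^2(1-\theta^2)$, because $1-\vartheta$ is nonnegative with bounded second derivatives. Writing $\theta$ for $\theta(Y)$, we put
\begin{equation}
R=\frac\delta{\cF+\delta},\qquad\Phi=1-R,\qquad\Gamma=1-\theta R\theta=(1-\theta^2)+\theta\Phi\theta .
\end{equation}

\begin{prop}\label{prop:main}
If $N\ell_*^2\ge c_0>0$ and $N$ is large, then for $0\le t\le t_*$
\[
\partial_s\la\Gamma\ra\le C\ell^{5/8}\Big(\la\Gamma\ra+\frac1{N\ell_*^2}\Big).
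\]
The constant depends on $c_0$, $L$ and $\vartheta$, but not on $t_*$ or $\psi_{N,0}$.
\end{prop}

\begin{proof}
We have $\cD\Gamma=\theta(\cD\Phi)\theta-2\re((\cD\theta)R\theta)$. Let $\psi=\psi_{N,t}$ and $\chi=R\theta\psi$. Since $\partial_s\delta=\frac34b\delta$ and $R\cF=\delta\Phi$, inequality \eqref{DF} gives
\[
\cD\Phi=\delta^{-1}R\big(\cD\cF-\tfrac34b\cF\big)R\le\frac{C\delta}b\,\Phi+\frac C{N\delta}+\frac C\delta R\,\zeta(Y)^2R .
\]
Moreover, $(\cF+\delta)\chi=\delta\theta\psi$ and $\zeta\theta=0$. Hence, by \eqref{comm} and $\cF\ge0$,
\[
0=\re\la\zeta^2\chi,(\cF+\delta)\chi\ra=\la\zeta\chi,(\cF+\delta)\zeta\chi\ra+\tfrac12\la\chi,[\zeta,[\zeta,\cF]]\chi\ra\ge\delta\|\zeta\chi\|^2-CN^{-2}.
\]
It follows that
\begin{equation}\label{term1}
\la\theta(\cD\Phi)\theta\ra\le\frac{C\delta}b\la\Gamma\ra+\frac C{N\delta}+\frac C{(N\delta)^2}.
\end{equation}

The function $\theta$ is constant along curves with constant coordinates, that is, $\partial_s\theta+\nabla\theta\cdot\la\phi_y,\dot f\phi_y\ra=0$. So \eqref{chain2} reads
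\[
\cD\theta=\nabla\theta(Y)\cdot A+O(\kappa^2/N),\qquad A=\overline{\dot f}-\la\phi_Y,\dot f\phi_Y\ra .
\]
By \eqref{onebody}, \eqref{Fbounds} and $R\cF R\le\delta\Phi$, we have $\|A\chi\|^2\le C(\delta\la\Gamma\ra+N^{-1})$. Also $\|\nabla\theta(Y)\psi\|^2\le C\kappa^2\la\Gamma\ra$. Therefore
\begin{equation}\label{term2}
|\la\psi,(\cD\theta)\chi\ra|\le C\kappa\sqrt\delta\Big(\la\Gamma\ra+\frac1{N\delta}\Big)+\frac{C\kappa^2}N .
\end{equation}
The claim follows from \eqref{term1}, \eqref{term2}, and
\[
\kappa\sqrt\delta=L\ell^{5/8},\qquad\frac\delta b\le CL^2\ell^{3/4},\qquad\frac1{N\delta}+\frac{\kappa^2}N\le\frac{2\ell^{3/4}}{N\ell_*^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Part (i) was noted in Section \ref{sec:mod}. We prove \eqref{upper} at time $t_*$. We may assume that $N$ is large and $N\ell_*^2\ge1$, since the bound is trivial otherwise. Take $L=1$, and $\vartheta$ with $1-\vartheta(g)^2\asymp\min\{1,|g|^2\}$. From $1=\theta+(1-\theta)$ and $(1-\theta)^2\le1-\theta^2$ we get
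\begin{equation}\label{PhiGamma}
\Phi\le2\Gamma,\qquad\Gamma\le2\Phi+3(1-\theta^2).
\end{equation}
Let $\cN_0=\overline{q_{\ph_t}}$, so that $\la\cN_0\ra=d_N(t)$. Since $\|q(y)-q(0)\|\le C|y|$,
\begin{equation}\label{NN0}
\cN\le2\cN_0+C(|Y|^2+N^{-1}),\qquad\cN_0\le2\cN+C(|Y|^2+N^{-1}).
\end{equation}

At time $0$ we have $\Phi\le C\cF/\ell_*^2$ and $1-\theta^2\le C|Y|^2/\ell_*^2$. Also $\la|Y|^2\ra\le C(d_N(0)+N^{-1})$ by Lemma \ref{lem:var}. With \eqref{Fbounds}, \eqref{PhiGamma} and \eqref{NN0}, this proves
\begin{equation}\label{Gammabound}
\la\Gamma\ra\le C\ell_*^{-2}\big(d_N(0)+N^{-1}\big)
\end{equation}
at $t=0$. By Proposition \ref{prop:main}, \eqref{integrable} and Gronwall's lemma, \eqref{Gammabound} holds on all of $[0,t_*]$.

At time $t_*$ we have $\theta=\vartheta(g)$. As $Y$, $\cF$ and $\delta$ are bounded, $|Y|^2\le C(1-\theta^2)\le C\Gamma$ and $\cN\le C\cF\le C\Phi\le C\Gamma$. Thus $d_N(t_*)\le C(\la\Gamma\ra+N^{-1})$ by \eqref{NN0}. Since $\ell_*\asymp r(t_*)$, this gives \eqref{upper}.
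\end{proof}

For Theorem \ref{thm3} we need a central limit theorem at a fixed time. For non-relativistic Bosons such a theorem is due to Ben Arous, Kirkpatrick, and Schlein \cite{BKS}.

\begin{lem}\label{lem:clt}
In the setting of Theorem \ref{thm3}, fix $t_1<T$. The law of $\sqrt NY$ in the state $\psi_{N,t_1}$ converges to a centered Gaussian law on $\bR^4$.
\end{lem}

\begin{proof}
Here constants may depend on $t_1$. Let $O$ be a real linear combination of the components of $f_{t_1}$. Let $e_t=i\ve_t$, where $\ve_t$ is the projected solution with $e_{t_1}=O\ph_{t_1}$. Put $O_t=|e_t\ra\la\ph_t|+|\ph_t\ra\la e_t|$.

The linearized flow is symplectic, so $(e_t,\ve_t')$ is constant for every projected solution $\ve'_t$. Hence the symbol $\dot O_t$ of Lemma \ref{lem:der} has no constant or linear term at $\ph_t$. Lemma \ref{lem:pos} for the constant family gives $\pm\cD\overline{O_t}\le C(\cN_0+N^{-1})$.

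The unitary $W_x=e^{ix\sqrt N\,\overline{O_t}}=(e^{ixO_t/\sqrt N})^{\otimes N}$ satisfies $W_x^*\cN_0W_x\le2\cN_0+C/N$ for $|x|\le1$. By Duhamel's formula and \eqref{upper},
\[
|\partial_s\la W_1\ra|\le\sqrt N\int_0^1\big|\la W_x(\cD\overline{O_t})W_{1-x}\ra\big|\,dx\le C\sqrt N\big(d_N(t)+N^{-1}\big)\le CN^{-1/2}.
\]
At time $0$, $\la W_1\ra=\cos^N(\|e_0\|/\sqrt N)\to e^{-\|e_0\|^2/2}$. At time $t_1$, $\pm(\overline O-\overline{O_{t_1}})\le C\cN_0$. The same estimate along the segment from $O_{t_1}$ to $O$ therefore shows that $\la e^{i\sqrt N\,\overline O}\ra\to e^{-\|e_0\|^2/2}$. Since $e_0$ is real linear in $O$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $t_*=t_N$. Then $\sqrt N\ell_*\to r_\infty$ and $b_*\to0$.

\emph{Step 1: the Gaussian.} At a fixed time $t_1$, let $(\sigma,a)$ be the coordinates of $Y$. They are defined with probability tending to one. By Lemma \ref{lem:clt}, $\sqrt N\sigma$ is tight, and $\sqrt Na$ converges in law to a centered Gaussian $\mathbb G_{t_1}$. It is isotropic by rotation invariance.

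Since $|a|\le C\ell|Y|$, Lemma \ref{lem:var} and \eqref{upper} bound the variance of $\mathbb G_{t_1}$ uniformly in $t_1$. We fix a sequence of times $t_1\to T$, independent of $(t_N)$, along which $\mathbb G_{t_1}$ converges to a Gaussian $\mathbb G$, possibly of variance zero.

\emph{Step 2: transport to time $t_N$.} For $w\in\bR^3$, repeat all constructions with $\ph$ replaced by $\tau_{\ell_*w}\ph$. The initial depletion relative to this solution is $O(N^{-1})$. At time $t_1$, the observable $Y$ is replaced by $Y-\ell_*w\cdot\overline{\nabla f_{t_1}}+O(N^{-1})$, and $\overline{\nabla f_{t_1}}$ converges in probability to $\partial y/\partial a$ at $g=0$. So the new coordinates are $(\sigma,a-\ell_*w)+o(N^{-1/2})$ in probability, and
\begin{equation}\label{thetalim}
\la\theta^2\ra_{t_1}\longrightarrow\int\vartheta(0,a/r_\infty-w)^2\,d\mathbb G_{t_1}(a).
\end{equation}

Next we use the formula $\la\chi,\Phi\chi\ra=\min_{\chi'}\{\|\chi-\chi'\|^2+\delta^{-1}\la\chi',\cF\chi'\ra\}$ with $\chi=\theta\psi$ and $\chi'=\theta R\psi$. The localization formula for $\theta$ and $(2-\theta^2)^{1/2}$, with \eqref{comm}, gives $\theta\cF\theta\le2\cF+C\kappa^2N^{-2}$. Hence
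\[
\theta\Phi\theta\le\Phi^2+2R\Phi+\frac{C\kappa^2}{N^2\delta}\le2\Phi+CL^{-2}.
\]
Our $\delta$ coincides with the one used in the proof of Theorem \ref{thm2} for the final radius $L\ell_*$. So \eqref{PhiGamma} and \eqref{Gammabound} give $\la\Phi\ra_{t_1}\le CL^{-2}$ for large $N$, with $C$ independent of $L$.

By Proposition \ref{prop:main} and \eqref{integrable}, $\la\theta R\theta\ra$ decreases by at most $C_L\ell(t_1)^{1/8}$ between $t_1$ and $t_N$. Letting $N\to\infty$ and then $t_1\to T$, we obtain from \eqref{thetalim}
\begin{equation}\label{survive}
\liminf_{N\to\infty}\la\theta R\theta\ra_{t_N}\ge\int\vartheta(0,a/r_\infty-w)^2\,d\mathbb G(a)-C_{\vartheta,w}L^{-2}.
\end{equation}

\emph{Step 3: summation.} Given a small $\epsilon>0$, choose finitely many disjoint closed cubes $\mathcal C_m\subset\bR^3$, with centers $w_m$ and diameters at most $\epsilon$, and cutoffs $\vartheta_m$ supported in $[-\epsilon,\epsilon]\times(\mathcal C_m-w_m)$. We do this so that the integrals $p_m$ on the right of \eqref{survive} satisfy $\sum_mp_m\ge1-\epsilon$. Then choose $L$ so that the errors in \eqref{survive} sum to at most $\epsilon$.

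Let $P_m$ be the operator $\theta R\theta$ at time $t_N$ for the $m$-th cube. For a self-adjoint $O$ with $\|O\|\le1$, let $o_m$ be the corresponding operator $o(Y)$. At time $t_N$ we have $\kappa=1$ and $\delta\to0$. So \eqref{comm}, \eqref{onebody} and \eqref{Fbounds} give, uniformly in $O$,
\begin{equation}\label{classical}
\|(\overline O-o_m)P_m\|\to0 .
\end{equation}
By \eqref{comm} and polynomial approximation, also $\|(\omega(\overline O)-\omega(o_m))P_m\|\to0$ for every continuous function $\omega$.

For $m\ne m'$, apply this to the function $O'$ equal to $\pm1$ on the two sides of a plane $\ell_*\Pi$, where $\Pi$ strictly separates $\mathcal C_m$ from $\mathcal C_{m'}$. Since $Q$ is positive and radial, $\la\phi_y,O'\phi_y\ra$ is bounded away from zero, with opposite signs, on the supports of the two cutoffs. Thus there is an $\omega$ with $\omega(\overline{O'})P_m=P_m+o(1)$ and $\omega(\overline{O'})P_{m'}=o(1)$. Hence $\|P_mP_{m'}\|\to0$.

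Consequently $P=\sum_mP_m$ satisfies $P^2\le P+o(1)$. For $\psi=\psi_{N,t_N}$, we get from \eqref{survive}
\[
\|(1-P)\psi\|^2\le1-\la P\ra+o(1)\le2\epsilon+o(1),\qquad\sum_m|\la P_m\ra-p_m|\le3\epsilon+o(1).
\]
Let $\hat o_m=\la\tau_{\ell_*w_m}\ph_{t_N},O\tau_{\ell_*w_m}\ph_{t_N}\ra$. The vector $(o_m-\hat o_m)P_m\psi$ has norm at most $C\epsilon\|P_m\psi\|$. These vectors are asymptotically orthogonal, since $[\omega(\overline{O'}),o_m]\to0$. With \eqref{classical} we conclude, uniformly in $O$, that
\[
\Tr O\gamma_{N,t_N}=\la\psi,\overline OP\psi\ra+O(\sqrt\epsilon)+o(1)=\sum_mp_m\hat o_m+O(\sqrt\epsilon)+o(1).
\]
As $\ell_*\|\nabla\ph_{t_N}\|\le C$, the last sum differs from the expectation of $O$ in the Gaussian mixture by $O(\epsilon)+o(1)$. Since $\epsilon$ is arbitrary, this proves convergence in trace norm. Finally, $\mathbb G$ cannot be a point mass, by Theorem \ref{thm1}.
\end{proof}

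\section{Properties of Symbols}\label{sec:symproof}

\begin{proof}[Proof of Lemma \ref{lem:pos}]
We may assume that $B$ has degree $n\ge3$.

\emph{Step 1: fixed $y$.} Write $\phi=\phi_y$, $q=q(y)$, $p=1-q$. We claim that, for a normalized symmetric state $\chi$ of $M\ge2n$ particles,
\begin{equation}\label{frozen}
\la\chi,B(y)_{1\dots n}\chi\ra\ge-\nu\|q_1\chi\|^2-\frac C\nu\|q_1q_2\chi\|^2-\frac CM\Big(1+\frac{m^2}\nu\Big).
\end{equation}
Let $\sT=q\sT q$ and $k$ represent the Hessian, and put $B_2=\sT\otimes1+\re|k\ra\la\phi\otimes\phi|$.

For $B_2$ we prove a version of the usual lower bound on Bogoliubov Hamiltonians (cf.\ \cite{NNS}). Let $\sT'=\sT+\nu q/2$. Varying the phase of $\ve$ gives $|\la k,\ve\otimes\ve\ra|\le\la\ve,\sT'\ve\ra$. By polarization, $|\la k,\ve\otimes\ve'\ra|^2\le\la\ve,\sT'\ve\ra\la\ve',\sT'\ve'\ra$. So $k'=(\sT'^{-1/2}\otimes1)k$ satisfies
\[
\|k'\|^2\le2m^2/\nu,\qquad\mathsf G:=\Tr_1|k'\ra\la k'|\le\sT' .
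\]
Let $A_j=|k'\ra\la\phi\otimes\phi|$, acting on the particles $1,j$, and let $A$ be the average of $A_2,\dots,A_M$. Put $x=\la\chi,\sT_1'\chi\ra$. By symmetry, $\la A_2\chi,A_3\chi\ra=\la\chi,p_1\mathsf G_2p_3\chi\ra\le x$. Hence $\|A\chi\|^2\le x+2m^2/(\nu(M-1))$. The pair term of $B_2$ equals $\re\la\sT_1'^{1/2}\chi,A\chi\ra$, so it is at least $-x-m^2/(\nu(M-1))$. This gives
\begin{equation}\label{quad}
\la\chi,B_2\chi\ra\ge-\frac\nu2\|q_1\chi\|^2-\frac{m^2}{\nu(M-1)} .
\end{equation}

Let $B_3$ be the compression of $B(y)-B_2\otimes1$ to symmetric tensors. Then $\la(\phi+\ve)^{\otimes n},B_3(\phi+\ve)^{\otimes n}\ra=O(\|\ve\|^3)$ for $\ve\perp\phi$. Insert $1=p+q$ in each slot on both sides of $B_3$. By polarization, all terms with at most two factors $q$ vanish. A remaining term with a factor $q$ on each side has expectation at most $C\|q_1\chi\|\|q_1q_2\chi\|$ in absolute value.

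Up to adjoints and relabeling, any other term has the form $A_n=q_1q_2q_nA_n$. For $n\le j\le M$, let $A_j$ be the same operator with the particle $n$ replaced by $j$. For $i\ne j$ we have $\la A_i\chi,A_j\chi\ra=\la A_iq_j\chi,A_jq_i\chi\ra$. Averaging over $j$, as in the counting method, we find
\[
|\la\chi,A_n\chi\ra|\le C\|q_1q_2\chi\|\big(\|q_1\chi\|^2+M^{-1}\big)^{1/2}.
\]
Together with \eqref{quad}, this proves \eqref{frozen}.

\emph{Step 2: variable $y$.} Let $\psi$ be a normalized symmetric state of $N$ particles. Let $M=\lfloor N/2\rfloor$, and let $Y'$ be the average of $f_t(x_j)$ over $j>M$. For fixed $x_{M+1},\dots,x_N$, we apply \eqref{frozen} with $y=Y'$, and then integrate over these variables. It remains to replace $Y'$ by the averages in the definition of $\Op$.

Let $J\subset\{1,\dots,n\}$, and permute the particles outside $J$ at random. Then $Y'$ is the mean of a sample drawn without replacement. So $Y'-Y_J$ has mean zero, second moment $O(N^{-1})$, and fourth moment $O(N^{-2})$. By Taylor's formula and the symmetry of $\psi$,
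\[
\la\psi,A(Y')_J\psi\ra=\la\psi,\Op(A)\psi\ra+O(N^{-1})
\]
for every symbol $A$ of degree $|J|$. We use this for $A=B$ and $A=q$.

The term with $q_1q_2$ needs a better error. Put $\hat q_j=q(Y_{12})_j$ for $j=1,2$. The vectors $\hat q_j\psi$ are symmetric in the particles $3,\dots,N$, so the moment bounds give
\[
\|q(Y')_1q(Y')_2\psi\|^2\le C\big(\|\hat q_1\hat q_2\psi\|^2+N^{-1}\|\hat q_1\psi\|^2+N^{-2}\big).
\]
Now $\hat q_j=q(Y_j)_j+O(N^{-1})$. By symmetry, $\|q(Y_1)_1\psi\|^2\le\|\cN\psi\|$ and $\la q(Y_1)_1\psi,q(Y_2)_2\psi\ra\le2\|\cN\psi\|^2$. Hence the last display is at most
\[
C\big(\|\cN\psi\|^2+N^{-1}\|\cN\psi\|^{1/2}+N^{-2}\big)\le C\big(\|\cN\psi\|^2+N^{-4/3}\big).
\]
This proves the lemma. Only the smoothness of $q(y)$ was used, so the constant family is covered as well.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:square}]
Let $A=B-cq$, and let $\Op'(A)$ be its quantization on the particles $2,\dots,N$. On all of $L^2(\bR^{3N})$ we have $\Op(A)=\Op'(A)+O(N^{-1})$. Also $[q(Y_1)_1,\Op'(A)]=O(N^{-1})$, because $q(Y_{1J})_1$ commutes with $A(Y_{1J})_J$ when $1\notin J$.

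Let $\psi$ be symmetric and normalized. The vector $\chi=q(Y_1)_1\psi$ is symmetric in the particles $2,\dots,N$, and $\|\chi\|^2\le\|\cN\psi\|$. Since $q(Y_1)_1$ is a projection, the hypothesis for $N-1$ particles gives
\[
\re\la\cN\psi,\Op(A)\psi\ra=\re\la\chi,\Op(A)\psi\ra=\la\chi,\Op'(A)\chi\ra+O(\|\chi\|/N)\ge-C\|\chi\|/N .
\]
Thus $c\|\cN\psi\|^2\le\|\cN\psi\|\|\Op(B)\psi\|+CN^{-1}\|\cN\psi\|^{1/2}$. Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:der}]
The Fourier multiplier of $h$ is Lipschitz. So for a smooth compactly supported function $G$, which may be operator valued,
\begin{equation}\label{hcomm}
\ell\,\|[h,G(\cdot/\ell)]\|\le C\int|\xi|\,\|\widehat G(\xi)\|\,d\xi .
\end{equation}
In particular $\dot f$ is bounded. Define
\[
\dot B=\partial_sB\otimes1+i\ell\sum_{j=1}^n\Big[h_j-\frac\lambda{|x_j-x_{n+1}|},B\otimes1\Big]+\nabla_yB\otimes\dot f .
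\]
By regularity and Hardy's inequality this is a symbol, and \eqref{chain} follows from \eqref{Hartree}. We have $0\le|x|^{-1}-(|x|+\alpha)^{-1}\le\alpha^{1/3}|x|^{-4/3}$, and $|x|^{-4/3}$ maps $H^{4/3}(\bR^3)$ into $L^2$. So inserting the cutoff changes $\dot B$ by $O((\alpha_N/\ell)^{1/3})=O(N^{-1})$.

Now apply $\cD$ to $B(Y_J)_J$. Interactions between two particles outside $J$ commute with it, and those inside $J$ contribute $O(N^{-1})$. In the commutator with an interaction between $J$ and $j\notin J$, we may replace $Y_J$ by $Y_{Jj}$, at a cost $O(N^{-2})$ for each $j$. Together with the explicit time dependence of $B$ and the kinetic energies in $J$, this produces the first two terms of $\dot B$.

For the kinetic energy of a particle $j\notin J$, Taylor's formula gives
\[
B(Y_J)=B^{(j)}+\frac1{N-n}\nabla B(Y_{Jj})\cdot f(x_j/\ell)+G_j(x_j/\ell).
\]
Here $B^{(j)}$ does not depend on $x_j$, and $G_j$ is supported in the support of $f$ and is $O(N^{-2})$ with all its derivatives. By \eqref{hcomm}, the $G_j$ contribute $O(N^{-1})$ in total. The middle terms, together with the time derivative of $f_t$ in $Y_J$, produce $\nabla_yB\otimes\dot f$ up to $O(N^{-1})$.

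For a scalar $\theta$, all interactions commute with $\theta(Y)$. The same computation applies with errors $O(\kappa^2N^{-2})$ for each $j$, which gives \eqref{chain2}.
\end{proof}

\section{Properties of the Approximate Profile}\label{sec:prof}

Let
\[
L_-=|\nabla|+1-\lambda_c|\cdot|^{-1}*Q^2,\qquad L_+f=L_-f-2\lambda_cQ\big(|\cdot|^{-1}*(Qf)\big),
\]
acting on real functions. The function $\sqrt{\lambda_c}\,Q$ is the ground state considered in \cite{CGWY}, and Theorem 1.2 of that paper states that
\begin{equation}\label{nondeg}
\ker L_+=\operatorname{span}\{Z_1,Z_2,Z_3\},\qquad\ker L_-=\operatorname{span}\{Q\}.
\end{equation}
Both operators have essential spectrum $[1,\infty)$. Since $Q$ is an optimizer, both are nonnegative on $Q^\perp$.

The trilinear map $(|\cdot|^{-1}*(f_1f_2))f_3$ is bounded on $H^k$ for $k\ge1$. It is covariant under dilations, and hence continuous on $\cX$. Bootstrapping the equation gives $Q\in H^k$ for all $k$.

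The curve $\ell\mapsto U_\ell Q$ solves the ground state equation with frequency $1/\ell$, and $L_+$ is invertible on radial functions. By the implicit function theorem the curve is smooth. So $Q\in\cX$, and differentiation gives $L_+Z_0=-Q$.

The conjugates of $L_\pm$ by translations and dilations are therefore smooth families of maps $H^{k+1}\to H^k$. It follows that $L_+^{-1}$ on radial functions, and $L_-^{-1}$ on $Q^\perp$, are continuous on $\cX$. We put
\[
w_j=L_-^{-1}Z_j\in\cX\cap Q^\perp,\qquad m_j=(w_j,Z_j)>0\qquad(j=0,\dots,3).
\]

Let $h_\ell=(\ell^2-\Delta)^{1/2}$. The multiplier of $h_\ell-|\nabla|$ is $\ell\,m(\xi/\ell)$, where $m(\xi)=(1+\xi^2)^{1/2}-|\xi|$ is bounded with all its derivatives $(\xi\cdot\nabla)^j$. So $h_\ell-|\nabla|$ maps $S^k$ into $S^{k+2}$. The same derivatives are also $O(|\xi|^{-1})$, and $Q\in\dot H^{-1/2}$ because $(|\nabla|+1)Q\in L^{3/2}$. Hence $\la Q,(h_\ell-|\nabla|)Q\ra\in S^4$.

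If $u=e^{is}U_\ell v(\ell)$ with $\dot\ell=-b$ and $\dot s=1/\ell$, then
\begin{equation}\label{residual}
i\partial_tu-hu+V[u]u=-\ell^{-1}e^{is}U_\ell\cR,\qquad\cR=(h_\ell+1-V[v])v-ibDv .
\end{equation}
We also set $e(v)=\ell\,\mathcal E(U_\ell v)-E\ell=\la v,h_\ell v\ra-\frac12\la v,V[v]v\ra-E\ell$.

\begin{lem}\label{lem:prof}
Let $b_0$ be as in \eqref{b0}. There are a radial $v\in Q+ib_0w_0+S^2$ with $\|v\|=1$, and a real $b\in b_0+S^2$, such that $\cR\in S^\infty$ and $e(v)\in S^\infty$.
\end{lem}

\begin{proof}
For each $k\ge2$ we find a pair $(v,b)$ of the stated form with
\begin{equation}\label{Hk}
\cR\in S^k,\qquad e(v)\in S^{k+1}.
\end{equation}
For $k=2$, take $b=b_0$ and let $v$ be the normalization of $Q+ib_0w_0$. Then $\cR\in S^2$, since $L_-w_0=\Lambda Q$. Expanding around the critical point $Q$ gives $e(v)\in m_0b_0^2-\beta/\lambda_c-E\ell+S^3=S^3$.

Assume \eqref{Hk}. Since $\|v\|=1$, we have $(v,Dv)=0$. This gives the identities
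\[
\im\la v,\cR\ra=0,\qquad2(Dv,\cR)=-\ell^2\partial_\ell\,\mathcal E(U_\ell v)=(1-\ell\partial_\ell)e(v).
\]
Hence $(Q,\im\cR)$ and $(Z_0,\re\cR)$ lie in $S^{k+1}$. Moreover, if $f\in S^k$ and $\|v+f\|=1$, then
\begin{equation}\label{dE}
e(v+f)-e(v)\in2(ibDv+\cR,f)+S^{2k}\subset2b_0(iZ_0,f)+S^{k+2}.
\end{equation}

First add $f=-L_+^{-1}\re\cR-iL_-^{-1}q_Q\im\cR\in S^k$ to $v$, and normalize. Since $(Q,f)=(Z_0,\re\cR)$, the normalizing factor lies in $1+S^{k+1}$. Now $\cR\in S^{k+1}$, and still $e(v)\in S^{k+1}$ by \eqref{dE}.

Next let $b'=-e(v)/(2m_0b_0)\in S^k$. Add $b'$ to $b$, add $ib'w_0$ to $v$, and normalize, again by a factor in $1+S^{k+1}$. The residual changes by an element of $ib'(L_-w_0-Z_0)+S^{k+1}=S^{k+1}$. By \eqref{dE}, now $e(v)\in S^{k+2}$. This is \eqref{Hk} for $k+1$.

The $k$-th corrections lie in $S^k$. As in Borel's lemma, we multiply them by cutoffs $\chi(\mu/\mu_k)$, where $\chi=1$ near $0$ and $\mu_k\to0$ fast enough, and sum over $k$. A last normalization gives the lemma.
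\end{proof}

On the range $\ell>\beta^K/2$ we have $\mu\le C\ell^{1/(2K)}$. So elements of $S^\infty$ are $O(\ell^\infty)$, and $u=e^{is}U_\ell v$ solves \eqref{Hartree} up to $O(\ell^\infty)$.

\section{Properties of the Linearized Dynamics}\label{sec:lin}

Write a solution of the linearization of \eqref{Hartree} around $u$ as $e^{is}U_\ell\xi$. With $\sK_v\xi=\lambda v\,(|\cdot|^{-1}*\re(\bar v\xi))$, the equation is
\[
i\partial_s\xi=\big(h_\ell+1-V[v]-ib\Lambda-2\sK_v\big)\xi .
\]
Define $\cA$ by $i\cA=h_\ell+1-V[v]-ib\Lambda-2q_v\sK_vq_v$. The operator $i\cA$ is symmetric for $(\cdot,\cdot)$. We write $\simeq$ for equality up to $O(\ell^\infty)$ times the appropriate power of $\|\xi\|$.

By \eqref{residual}, $v$ solves the above equation without the term $\sK_v$, up to $O(\ell^\infty)$. Also, $\sK_v(iv)=0$, and $\la v,\sK_v\xi\ra$ is real. So if $\xi=(\nu_1+i\nu_2)v+\ve$ with $\ve\perp v$, then
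\begin{equation}\label{triang}
\partial_s\nu_1\simeq0,\qquad\partial_s\nu_2\simeq2\la v,\sK_v(\nu_1v+\ve)\ra,\qquad\partial_s\ve\simeq\cA\ve+2i\nu_1q_v\sK_vv .
\end{equation}
The derivatives $\partial_tu$ and $\partial_ju$ solve the linearized equation up to $O(\ell^\infty)$. They have $\nu_1=0$, and $\ve=(b/\ell)z_0$ and $\ve=z_j/\ell$ respectively. Hence
\begin{equation}\label{zeq}
\partial_sz_j\simeq\cA z_j-\omega_jz_j,\qquad\omega_0=b(1-\ell\partial_\ell\log b),\qquad\omega_1=\omega_2=\omega_3=b .
\end{equation}
By \eqref{b0}, $0\le\omega_j\le2b$.

We remove the zero modes by setting
\[
M_-=L_-+|Q\ra\la Q|,\qquad M_+=q_QL_+q_Q+|Q\ra\la Q|+\sum_{j=0}^3|w_j\ra\la w_j| .
\]
By \eqref{nondeg} and $L_+Z_0=-Q$, the kernel of $q_QL_+q_Q\ge0$ on $Q^\perp$ is spanned by $Z_0,\dots,Z_3$. As $(w_j,Z_k)=m_j\delta_{jk}$, both $M_\pm$ are comparable to $|\nabla|+1$ as forms. As in the diagonalization of Bogoliubov Hamiltonians \cite{GS,NNS}, we introduce
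\begin{equation}\label{Sigma}
\Sigma=M_-^{1/2}\big(M_-^{1/2}M_+M_-^{1/2}\big)^{-1/2}M_-^{1/2}=\frac2\pi\int_0^\infty\big(M_++x^2M_-^{-1}\big)^{-1}dx .
\end{equation}

\begin{lem}\label{lem:Sigma}
We have $c\le\Sigma\le C$, $\Sigma M_+\Sigma=M_-$, and $\Sigma^{-1}Z_j=\sqrt{m_j}\,w_j$. The kernels of $\Sigma-1$ and $\Sigma^{-1}-1$ belong to $\cX_2$.
\end{lem}

\begin{proof}
If $M_+$ is replaced by $M_-$, then \eqref{Sigma} equals $1$. This gives the bounds on $\Sigma$, and $\Sigma M_+\Sigma=M_-$ is immediate from the definition. The formula for $\Sigma^{-1}Z_j$ follows from $(M_++x^2M_-^{-1})Z_j=(m_j+x^2)w_j$. By the resolvent identity,
\[
\Sigma-1=\frac2\pi\int_0^\infty\big(M_++x^2M_-^{-1}\big)^{-1}\,(M_--M_+)\,\re(M_-+ix)^{-1}\,dx .
\]
The first factor has norm $O((1+x)^{-1})$ on $L^2$. The second is Hilbert--Schmidt from $H^{-2/5}$ to $L^2$, because $Q(x_1)Q(x_2)/|x_1-x_2|$ lies in $H^{2/5}(\bR^6)$. The third has norm $O((1+x)^{-1/15})$ from $H^{-4/3}$ to $H^{-2/5}$. So $\Sigma-1$ is Hilbert--Schmidt from $H^{-4/3}$ to $L^2$. By symmetry its kernel lies in $H^{4/3}$.

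Now conjugate by $\tau_aU_\ell$ and differentiate in $(\ell,a)$. The derivatives of $M_+$ and $M_-^{-1}$ are bounded as forms by multiples of $M_+$ and $M_-^{-1}$. The derivatives of $M_-$, multiplied by $(M_-+ix)^{-1}$, are uniformly bounded on each Sobolev space. Since also $Q,w_j\in\cX$, all three bounds hold for the derivatives as well. This proves the claim for $\Sigma-1$. For the inverse, use $\Sigma^{-1}-1=-(\Sigma-1)+(\Sigma-1)\Sigma^{-1}(\Sigma-1)$.
\end{proof}

\begin{lem}\label{lem:F}
There is a form $F$ satisfying parts (a) and (b) of Proposition \ref{prop:F} with the following property. Its derivative $F'$ along solutions of $\partial_s\ve=\cA\ve$, at points $\ve\perp v$, has Hilbert--Schmidt norm at most $Cb$, and
\[
-CbF(\ve)-O(\ell^\infty)\|\ve\|^2\le F'(\ve)\le\tfrac18bF(\ve)+O(\ell^\infty)\|\ve\|^2 .
\]
\end{lem}

\begin{proof}
We compute on $\cX$. All resulting forms are bounded and extend by density.

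\emph{Step 1: reduction.} By parity, $(w_j,z_k)=0$ for $j\ne k$, and $(iz_j,z_k)=0$ for all $j,k$. For $\ve\in L^2$ define
\[
g_j=\frac{(w_j,\ve)}{(w_j,z_j)},\qquad\eta=\ve-\sum_jg_jz_j=\eta_1+i\eta_2,\qquad p_j=(iz_j,\ve)=(iz_j,\eta).
\]
Then $(w_j,\eta)=0$, and $\|\eta\|$ is comparable to the distance in (b). By \eqref{zeq} and the symmetry of $i\cA$,
\begin{equation}\label{etaeq}
\partial_sp_j\simeq-\omega_jp_j,\qquad\partial_s\eta\simeq\cA\eta-\sum_jc_jz_j,\qquad c_j=\partial_sg_j-\omega_jg_j .
\end{equation}

If $\ve\perp v$, then $\eta\perp v$. So $\cA\eta$ does not change if we add $|v\ra\la v|+\sum_jw_j(w_j,\cdot)$ to $i\cA$. Since $v\in Q+ibw_0+S^2$, the modified operator equals $\cA_0+b\cA_1+\cA_2$, where
\[
\cA_0\eta=M_-\eta_2-iM_+\eta_1 .
\]
The operator $\cA_1$ is independent of $(\ell,\beta)$, $i\cA_1$ is symmetric, and $\cA_1+\Lambda$ is Hilbert--Schmidt. The remainder $\cA_2$ is the sum of an antisymmetric operator of norm $O(b^2)$ and an operator of Hilbert--Schmidt norm $O(b^2)$. Differentiating $(w_j,\eta)=0$ and using $(w_j,\cA_0\eta)=(iZ_j,\eta)$, we find
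\begin{equation}\label{cj}
|c_j|\le C(|p|+b\|\eta\|)+O(\ell^\infty)\|\ve\| .
\end{equation}

\emph{Step 2: the number of quasi-particles.} Let $\cU\eta=\Sigma^{-1/2}\eta_1+i\Sigma^{1/2}\eta_2$ and $F_0(\eta)=\|\cU\eta\|^2\ge c_2\|\eta\|^2$. By Lemma \ref{lem:Sigma},
\[
\cU\cA_0\cU^{-1}=-i\Omega,\qquad\Omega=\Sigma^{-1/2}M_-\Sigma^{-1/2}=\Sigma^{1/2}M_+\Sigma^{1/2}\ge c .
\]
The operator $\Omega$ is self-adjoint with domain $\Sigma^{1/2}H^1=\Sigma^{-1/2}H^1$. In particular $F_0(\eta,\cA_0\eta)=0$. Moreover, $F_0(Z_j,\eta)=\sqrt{m_j}(w_j,\eta)=0$, so that
\begin{equation}\label{F0z}
|F_0(z_j,\eta)|\le Cb\|\eta\| .
\end{equation}

\emph{Step 3: the first order correction.} Consider $F_0'(\eta)=2F_0(\eta,\cA_1\eta)$ as a form on all of $L^2$. It is Hilbert--Schmidt, because $[\Lambda,\Sigma^{\pm1}]$ is. Let $J=\cU^{-1}i\,\cU$, that is, $J\eta=-\Sigma\eta_2+i\Sigma^{-1}\eta_1$. Then $J$ preserves $\cX$, $J^2=-1$, and $F_0'(\eta)=2(J\eta,i\cA_1\eta)$. Since $i\cA_1$ is symmetric, $F_0'(J\eta)=-F_0'(\eta)$. Therefore
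\[
F_0'(\eta)=\re\la k_0,\cU\eta\otimes\cU\eta\ra\qquad\text{for some }k_0\in L^2(\bR^6).
\]
If $F_1(\eta)=\re\la k_1,\cU\eta\otimes\cU\eta\ra$, then $2F_1(\eta,\cA_0\eta)$ has the same form, with kernel $i(\Omega\otimes1+1\otimes\Omega)k_1$.

The operator $\Omega\otimes1+1\otimes\Omega$ is invertible, and the algebraic tensor square of the domain of $\Omega$ is a core for it. So we can choose $k_1$ in this core such that
\begin{equation}\label{cohom}
|F_0'(\eta)+2F_1(\eta,\cA_0\eta)|\le\frac{c_2}{32}\|\eta\|^2 ,
\end{equation}
with room to spare. Then $F_1$ is a finite sum of products $(f,\eta)(f',\eta)$ with $f,f'\in H^1$. By approximation in $H^1$, we may take $f,f'$ to be Schwartz functions.

\emph{Step 4: conclusion.} Define
\[
F(\ve)=F_0(\eta)+bF_1(\eta)+C_1|p|^2 .
\]
For small $\mu$, properties (a) and (b) follow from Lemma \ref{lem:Sigma}. By \eqref{etaeq}--\eqref{cohom} and $\partial_sb=O(b^2)$,
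\[
\big|\partial_s\big(F_0(\eta)+bF_1(\eta)\big)\big|\le\frac{c_2}{32}b\|\eta\|^2+Cb^2\|\eta\|^2+Cb|p|\|\eta\|+O(\ell^\infty)\|\ve\|^2 .
\]
Also $\partial_s|p|^2\simeq-2\sum_j\omega_jp_j^2\le0$. Choose $C_1$ so that $C|p|\|\eta\|\le\frac{c_2}{32}\|\eta\|^2+\frac{C_1}8|p|^2$, and then take $\mu$ small. This gives both inequalities for $F'$.

Finally, $F'$ is the sum of $bF_0'(\eta)$, of $2F_0(\eta,\cA_2\eta)$, and of terms of bounded rank and norm $O(b)$. The second form has Hilbert--Schmidt norm $O(b^2)$. Indeed, $F_0-\|\cdot\|^2$ is Hilbert--Schmidt, and the antisymmetric part of $\cA_2$ does not contribute to $(\eta,\cA_2\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sol}]
We take $v$ and $b$ from Lemma \ref{lem:prof}. For a solution $\xi$ of the linearized equation, let
\[
I=\mu^{-2}\nu_1^2+F(\ve)+\mu^2|g|^2+\mu^4\nu_2^2,\qquad\text{so that}\qquad c\mu^4\|\xi\|^2\le I\le C\mu^{-2}\|\xi\|^2 .
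\]
By \eqref{triang}, \eqref{etaeq}, \eqref{cj} and Lemma \ref{lem:F}, we have, up to $O(\ell^\infty)$ errors,
\[
|\partial_sF|\le C\big(bF+|\nu_1|\sqrt F\big),\quad|\partial_sg|\le C\big(b|g|+\sqrt F+|\nu_1|\big),\quad|\partial_s\nu_2|\le C\big(|g|+\sqrt F+|\nu_1|\big).
\]
Hence $|\partial_sI|\le CbI=CI|\partial_s\log\ell|$.

So the propagator $\Theta(t,t')$ of the linearization around $u$ has norm at most $C\ell(t')^{-C}$ on $L^2$ for $t\le t'$. A spatial derivative of order $k$ of a solution satisfies the same equation, with a source bounded by a power of $1/\ell$ times the $H^{k-1}$ norm of the solution. By induction,
\[
\|\Theta(t,t')\|_{H^k\to H^k}\le C_k\,\ell(t')^{-C_k},\qquad t\le t' .
\]

Let $T_+$ be the time at which $\ell=\beta^K/2$. We look for $\ph=u+w$ with
\[
w(t)=-\int_t^{T_+}\Theta(t,t')\big(\mathsf r(t')+\mathsf n(w(t'))\big)\,dt' .
\]
Here $\mathsf r=O(\ell^\infty)$ comes from \eqref{residual}, and $\mathsf n(w)$ collects the quadratic and cubic terms. On the ball of radius $\epsilon\le1$ in $H^k$, $k\ge1$, the map $\mathsf n$ has Lipschitz constant at most $C_k\ell^{-C_k}\epsilon$.

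Fix $k$, and let $n$ be large depending on $k$. The right-hand side is then a contraction on the set of radial $w$ with $\|w(t)\|_{H^k}\le\ell(t)^n$, on an interval $\ell\le\ell_{k,n}$ with $\ell_{k,n}$ independent of $\beta$. By uniqueness, all these fixed points agree with the one obtained for $k=1$ and a fixed $n$, and we use that one to choose $\ell_0$. On the remaining range $\ell\ge\ell_{k,n}$, the $H^k$ norm is bounded by persistence of regularity.

Thus $w=O(\ell^\infty)$ in every $H^k$, and the equation gives the same for its time derivatives. Letting $t\to T_+$ in the conservation laws gives $\|\ph_t\|=1$, and $\mathcal E(\ph_t)=E$ when $\beta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:F}]
We take $F$ from Lemma \ref{lem:F}, so only (c) remains. In rescaled variables, a projected solution around $\ph$ solves $\partial_s\ve=\widetilde\cA\ve$, where $\widetilde\cA$ is $\cA$ with $v$ replaced by $e^{-is}U_\ell^{-1}\ph_t=v+O(\ell^\infty)$. The difference $\widetilde\cA-\cA$ is the sum of an antisymmetric multiplication operator and a Hilbert--Schmidt operator, both $O(\ell^\infty)$. Also $\la v,\ve\ra=O(\ell^\infty)\|\ve\|$. Since $F-\|\cdot\|^2$ is Hilbert--Schmidt, the derivative computed in Lemma \ref{lem:F} changes by a form of Hilbert--Schmidt norm $O(\ell^\infty)$. As $\ell\le Cb^2$, part (c) follows.
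\end{proof}

\begin{thebibliography}{99}

\bibitem{BKS} G. Ben Arous, K. Kirkpatrick, B. Schlein, \emph{A central limit theorem in many-body quantum dynamics}, Comm. Math. Phys. 321 (2013).

\bibitem{BDN} L. Bo{\ss}mann, C. Dietze, P. T. Nam, \emph{Focusing dynamics of 2D Bose gases in the instability regime}, arXiv:2307.00956.

\bibitem{BH} F. Brand\~ao, A. Harrow, \emph{Quantum de Finetti theorems under local measurements with applications}, Comm. Math. Phys. 353 (2017).

\bibitem{BDFGL} S. Breteaux, C. Dietze, J. Faupin, V. Grasselli, J. Lee, \emph{Propagation estimates for the many-body boson star equation}, arXiv:2610.36388.

\bibitem{BS} M. Brooks, R. Seiringer, \emph{Validity of Bogoliubov's approximation for translation-invariant Bose gases}, Probab. Math. Phys. 3 (2022).

\bibitem{CGWY} P. Chen, Q. Guo, J. Wei, Y. Yu, \emph{Uniqueness and nondegeneracy of ground state for the $L^2$-critical boson star equation}, arXiv:2609.23771.

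\bibitem{CWB} J. G. Cosme, C. Weiss, J. Brand, \emph{Center-of-mass motion as a sensitive convergence test for variational multimode quantum dynamics}, Phys. Rev. A 94 (2016), 043603.

\bibitem{ES} A. Elgart, B. Schlein, \emph{Mean field dynamics of boson stars}, Comm. Pure Appl. Math. 60 (2007).

\bibitem{FL} J. Fr\"ohlich, E. Lenzmann, \emph{Blowup for nonlinear wave equations describing boson stars}, Comm. Pure Appl. Math. 60 (2007).

\bibitem{GS} P. Grech, R. Seiringer, \emph{The excitation spectrum for weakly interacting bosons in a trap}, Comm. Math. Phys. 322 (2013).

\bibitem{KP} A. Knowles, P. Pickl, \emph{Mean-field dynamics: singular potentials and rate of convergence}, Comm. Math. Phys. 298 (2010).

\bibitem{KLR} J. Krieger, E. Lenzmann, P. Rapha\"el, \emph{Nondispersive solutions to the $L^2$-critical half-wave equation}, Arch. Ration. Mech. Anal. 209 (2013).

\bibitem{Lee} J. O. Lee, \emph{Rate of convergence towards semi-relativistic Hartree dynamics}, Ann. Henri Poincar\'e 14 (2013); arXiv:1111.4735.

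\bibitem{L} E. Lenzmann, \emph{Well-posedness for semi-relativistic Hartree equations of critical type}, Math. Phys. Anal. Geom. 10 (2007).

\bibitem{LY} E. H. Lieb, H.-T. Yau, \emph{The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics}, Comm. Math. Phys. 112 (1987).

\bibitem{MS} A. Michelangeli, B. Schlein, \emph{Dynamical collapse of boson stars}, Comm. Math. Phys. 311 (2012).

\bibitem{NNS} P. T. Nam, M. Napi\'orkowski, J. P. Solovej, \emph{Diagonalization of bosonic quadratic Hamiltonians by Bogoliubov transformations}, J. Funct. Anal. 270 (2016).

\bibitem{Ng} D.-T. Nguyen, \emph{Many-body blow-up profile of boson stars with external potentials}, Rev. Math. Phys. 31 (2019).

\bibitem{P} P. Pickl, \emph{A simple derivation of mean field limits for quantum systems}, Lett. Math. Phys. 97 (2011).

\bibitem{RaS} P. Rapha\"el, J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).

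\bibitem{RS} I. Rodnianski, B. Schlein, \emph{Quantum fluctuations and rate of convergence towards mean field dynamics}, Comm. Math. Phys. 291 (2009).

\bibitem{W} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).

\end{thebibliography}

\end{document}
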